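\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bp}{\mathbf p}
\newcommand{\one}{\mathbf 1}
\newcommand{\Leff}{L_{\mathrm{eff}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\title{Anderson localization of light in three-dimensional dielectrics\\
of arbitrarily small contrast,\\ throughout any prescribed frequency band}
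\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that light can be Anderson localized in three dimensions by a
lossless, non-magnetic, isotropic dielectric of arbitrarily small contrast.
Given a compact band of positive frequencies, we construct a periodic scalar
permittivity and multiply it by independent, identically distributed factors
on the cells of a cubic lattice. The resulting permittivity is uniformly as
close to $1$ as we wish. Almost surely the Maxwell operator has no spectral
gap, and its spectrum in the whole band is pure point, with exponentially
decaying eigenfunctions. Strong dynamical localization holds as well. Earlier
theorems start from a crystal with a complete band gap and apply only near
that gap. Our band may be arbitrarily wide.
\end{abstract}

\textbf{Keywords}: Maxwell equations, Anderson localization, Low contrast,
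Multiple scattering, High order homogenization.
\bigskip

\textbf{AMS subject classification:} 35Q61, 82B44, 47B80, 35B27, 78A48.

\section{General setting and main results}
\subsection{General setting}

John \cite{John84} and Anderson \cite{Anderson} proposed forty years ago that
multiple scattering in a disordered transparent medium could stop the
propagation of light. Whether a three-dimensional dielectric can do this, and
how strong its contrast must be, has been debated ever since, see
\cite{SP}. Numerical work finds no localization among random point dipoles
\cite{SS}, nor in random packings of dielectric spheres, even at very large
refractive index \cite{Yamilov}.
\bigskip

A second proposal of John \cite{John87} is to put disorder on a photonic
crystal with a complete band gap. Figotin and Klein \cite{FK} proved that
this produces localized states near the edges of the gap, and their theory
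was extended in \cite{GK,KK}. These results leave two questions. The first is
whether a large contrast is needed. The gap is a hypothesis in those works,
and the crystals found numerically have an index ratio far from $1$: about
$1.9$ in \cite{Men} and, recently, $1.55$ in \cite{Itin}. Heuristic arguments
for gaps at small contrast are given in \cite{Maiwald}. The second question is
whether localization can hold on a wide band. At small contrast the gaps are
necessarily narrow. A wide band thus contains spectrum of the background
crystal, where no argument based on a gap of that crystal applies.
\bigskip

We answer both questions. Our medium contains two systems of parallel walls
in each coordinate direction. No wall is opaque at all frequencies, but at
each frequency of the band one of the two systems is. Space is then divided
into almost isolated cavities, in a way which depends on the frequency, and a
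weak disorder puts the cavities out of resonance.

We first obtain the walls in a separable model, built on a deformed de Rham
complex as in \cite{Witten}. We use Avila's idea \cite{Avila} of making a
one-dimensional spectrum thin by placing many mirrors in a row, and the
observation of Damanik, Fillman and Gorodetski \cite{DFG} that sums of thin
spectra are thin. The model is not a dielectric. The main step is to show
that a weak, rapidly oscillating permittivity reproduces it to any algebraic
order, at all frequencies of the band at once. The correctors in this step
are those of high order homogenization \cite{BP}. Designing interactions by
second order perturbation is familiar from quantum complexity theory
\cite{KKR}. Walls made of a gapped crystal were used by Ammari, Gao and Qiu
\cite{AGQ} to open gaps for planar operators. Our multiscale step follows
Spencer \cite{Spencer}.
\bigskip

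The next subsection states the result. Section 2 treats the separable model
and Section 3 realizes it by a dielectric. Section 4 introduces the disorder
and completes the proof. An algebraic lemma is proved in the Appendix.

\subsection{Main results}

For a real symmetric, bounded, uniformly positive permittivity $\eps$, let
\[
 \cM_\eps:=\curl\eps^{-1}\curl
\]
be the self-adjoint operator on $L^2(\R^3;\mathbb C^3)$ given by the form
$\int\eps^{-1}\curl H\cdot\overline{\curl H}$. The permeability is $1$, and
the spectral parameter $\lambda$ is the square of the frequency. By a change
of the unit of length, any compact band of positive frequencies becomes
$\lambda\in[1,R]$. We write $Q_r(x)$ for the open cube of side $r$ centered
at $x$, and $Q_r:=Q_r(0)$. Our random media have the form
\begin{equation}\label{medium}
 \eps(x)=\eps_0(x)\,e^{s_i},\qquad x\in i+[0,1)^3,\quad i\in\Z^3,
\end{equation}
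with independent, identically distributed real variables $s_i$.

\begin{theorem}\label{main}
Let $0<\delta\le1/2$ and $R>1$. There exist $q\in\N$, a $q\Z^3$-periodic
scalar function $\eps_0$ taking two values, and a bounded probability density
for the $s_i$, positive on $[0,\delta/3]$ and zero elsewhere, such that the
medium \eqref{medium} has the following properties.
\begin{enumerate}
\item $|\eps(x)-1|\le\delta$ for all $x$.
\item Almost surely, $\spec\cM_\eps=[0,\infty)$.
\item Almost surely, the spectrum in $[1,R]$ is pure point, and each
corresponding eigenfunction satisfies $\|H\|_{L^2(Q_1(x))}\le Ce^{-c|x|}$ for
some $C,c>0$.
\item For every $n\in\N$,
\[
 \mathbb E\,\sup_{t\in\R}\bigl\||x|^n e^{-it\sqrt{\cM_\eps}}\,
 \one_{[1,R]}(\cM_\eps)\,\one_{Q_1}\bigr\|_{HS}^2<\infty .
\]
\end{enumerate}
\end{theorem}

We add some remarks before the proof.
\begin{itemize}
\item The ratio $R$ is independent of $\delta$. For example, all visible
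frequencies can be localized by a medium whose index varies by less than one
percent.
\item The background $\eps_0$ is designed, and its period is enormous. The
theorem shows that Maxwell's equations impose no threshold of contrast and no
limit of relative bandwidth. It says nothing about powders or sphere packings.
\item We do not keep $\eps_0$ fixed as $\delta\to0$. So there is no conflict
with the extended states expected for weak disorder on a fixed background.
\end{itemize}

Besides standard elliptic and Floquet theory, we use the following published
results. The first is the bootstrap multiscale analysis of \cite{GK}, whose
hypotheses are verified for Maxwell operators in \cite{FK,KK}.

\begin{theorem}[\cite{FK,GK,KK}]\label{msa}
Let $\eps$ be given by \eqref{medium}, where $\eps_0$ is measurable,
$q\Z^3$-periodic and bounded between positive constants. Let the $s_i$ have a
bounded density, positive on a compact interval and zero elsewhere. Let
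$\cM_L$ be the operator on $Q_L$ with periodic boundary conditions. Suppose
that $\lambda>0$ is in the almost sure spectrum and that
\begin{equation}\label{start}
 \limsup_{L\in6q\N}\ \Prob\Bigl(\bigl\|\one_{Q_L\setminus Q_{2L/3}}
 (\cM_L-\lambda)^{-1}\one_{Q_{L/3}}\bigr\|\le L^{-7}\Bigr)=1 .
\end{equation}
Then conclusions 3 and 4 of Theorem \ref{main} hold with $[1,R]$ replaced by
any sufficiently small interval around $\lambda$.
\end{theorem}

(The criterion of \cite{GK} asks for less: a boundary belt in place of
$Q_L\setminus Q_{2L/3}$, any exponent larger than $6$, and probability larger
than $1-841^{-3}$ at one large scale.) We also need two facts on
$H$-convergence, which is a local notion, see \cite{Allaire,Tartar}.
\begin{itemize}
\item[(H1)] Let $\eps_n$ $H$-converge to $\eps$ and $E_n\rightharpoonup E$ in
$L^2_{loc}$. If $\curl E_n$ and $\dive(\eps_nE_n)$ are precompact in
$H^{-1}_{loc}$, then $\eps_nE_n\rightharpoonup\eps E$.
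\item[(H2)] For $0<\alpha<\beta$ there are $\eps_*\in(\alpha,\beta)$ and a
neighborhood of $\eps_*I$ in the real symmetric matrices such that every
measurable field with values in this neighborhood is an $H$-limit of scalar
fields with values in $\{\alpha,\beta\}$.
\end{itemize}
Fact (H2) is contained in the description of the two-phase $G$-closure
\cite[Chapter 2]{Allaire}. One takes $\eps_*$ strictly between the two
Hashin--Shtrikman bounds for equal volume fractions.

\section{A separable model}

In Sections 2 and 3, $a$ is a small parameter with $1/a\in\N$, and
$\lambda\in[1,R]$. The constants $C,c>0$ depend only on $R$ and on the
Sobolev indices involved. For a function $b$ of $x$, the notation $b=O(a^r)$
means $\|\partial^\beta b\|_\infty\le C_\beta a^r$ for every $\beta$.

\subsection{Blocks of mirrors}

For a real function $W$ of one variable we set
\[
 d:=\frac{d}{dx}+\lambda W,\qquad
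 \cD:=\begin{pmatrix}0&d^*\\ d&0\end{pmatrix}.
\]
The factor $\lambda$ in front of $W$ will be needed in Section 3. The
spectrum of $\cD$ is symmetric about $0$, and $\cD^2=d^*d\oplus dd^*$.

Put $g=a^5$, $\ell=a^{-6}$ and $\mu_n=a^4/2+ng$ for
$0\le n\le\lceil2R/g\rceil$. Fix $\chi\in C_c^\infty(0,3)$ with
$0\le\chi\le1$ and $\chi=1$ on $[1,2]$. The \emph{block} $A$ is the function
$W_A$ obtained by placing side by side the following pieces, each of length
$3\ell$:
\begin{equation}\label{pieces}
 a^4\chi(x/\ell),\qquad
 \frac{d}{dx}\Bigl(\chi(x/\ell)\,\frac{g}{\mu_n}\sin2\mu_nx\Bigr),\quad
 0\le n\le\lceil2R/g\rceil .
\end{equation}
Its length is an integer $\Lambda\le Ca^{-11}$. For $\rho\in[1,2]$, the block
$B$ is $\rho W_A(\rho x)$, of length $\Lambda/\rho$. Every concatenation $W$
of such blocks is smooth and satisfies $W=O(a^4)$. For a word $w$ of three
letters from $\{A,B\}$, let $\cD_w(\lambda)$ be the operator $\cD$ on the
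circle made of the three corresponding blocks.

\begin{lemma}\label{thin}
Let $W$ be a periodic concatenation of blocks, with any period. If
$\mu\in\spec\cD$ and $|\mu|\le2R$, then
$\dist(\mu,\spec\cD_w(\lambda))\le Ce^{-c/a}$ for some three-letter word $w$
occurring in $W$. Moreover, all eigenvalues of $\cD_{AAA}(\lambda)$ have
modulus at least $c/\Lambda$.
\end{lemma}

\begin{proof}
We may assume $\mu\ge0$. For a real solution of $\cD u=\mu u$, the function
$z=u_1+iu_2$ solves $z'=-i\mu z-\lambda W\bar z$. We claim that each block
contains an interval of length at least $\ell/2$, and a real quadratic form
$N(x,u)$ on it, such that along solutions
\begin{equation}\label{lyap}
 |N|\le2|u|^2,\qquad N'\ge\tfrac g2|u|^2 .
\end{equation}
By scaling, it is enough to treat the block $A$. If $\mu\le a^4/2$, we use the
middle third of the first piece and $N=-\operatorname{Re}z^2$. Then
$N'\ge(2\lambda a^4-2\mu)|z|^2\ge a^4|z|^2$. Otherwise $|\mu-\mu_n|\le g/2$
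for some $n$. On the middle third of that piece $W=2g\cos2\mu_nx$, and
$v=e^{i\mu_nx}z$ solves
\[
 v'=-i(\mu-\mu_n)v-\lambda g\,(1+e^{4i\mu_nx})\,\bar v .
\]
For $N=-\operatorname{Re}v^2-\frac{\lambda g}{2\mu_n}\sin(4\mu_nx)|v|^2$ we
get $N'\ge(2\lambda g-g-2\lambda^2g^2/\mu_n)|v|^2$. Since $g/\mu_n\le2a$, this
proves \eqref{lyap}. For a complex solution, we add the forms of its real and
imaginary parts.

Now take a Bloch solution with $\max|u|=|u(x_*)|=1$. On each of the above
intervals, $|N|\le2$ and $N'\ge g|N|/4$. Hence
$|N|\le2e^{-cg\ell}=2e^{-c/a}$ on the middle third of the interval.
Integrating \eqref{lyap}, we find that the $L^2$ norm of $u$ on this middle
third is at most $Ce^{-c/a}$. Cut $u$ off there, in the block before and in
the block after the one containing $x_*$. The result is supported in three
consecutive blocks. Its norm is at least $c$, because $|u'|\le C|u|$, and its
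image under $\cD-\mu$ has norm at most $Ce^{-c/a}$. This gives the first
assertion.

For the periodic repetition of $A$, \eqref{pieces} gives
$\lambda\int_y^xW\ge(x-y)/\Lambda-C$ for $y<x$. Indeed, the first piece is
nonnegative with integral at least $1$, and the others are derivatives of
compactly supported functions bounded by $2a$. On the circle, $d$ is
therefore inverted by
$h\mapsto\int_{-\infty}^x\exp(-\lambda\int_y^xW)h(y)\,dy$, which has norm at
most $C\Lambda$.
\end{proof}

\subsection{The model operator and the choice of the walls}

Let $W=(W_1(x_1),W_2(x_2),W_3(x_3))$ and $d_j=\partial_j+\lambda W_j$. Define
$\nabla_W$ and $\curl_W$ by replacing $\partial_j$ with $d_j$. Let $f$ be a
function with
\begin{equation}\label{fcond}
 |f(\lambda)-\lambda|+|f'(\lambda)-1|\le Ca^2\quad\text{on }[1,R].
\end{equation}
It will be fixed in \eqref{fdef}, independently of $W$. The model is
\[
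 L_0:=\curl_W^*\curl_W-f(\lambda).
\]
For $j\ne k$, the operator $d_j$ commutes with $d_k$ and $d_k^*$. Hence
$\curl_W\nabla_W=0$, and
\[
 \cH:=\curl_W^*\curl_W+\nabla_W\nabla_W^*
\]
is diagonal. Its first entry is $d_1d_1^*+d_2^*d_2+d_3^*d_3$, and the others
are obtained by cyclic permutation. Thus $\cH$ equals $-\Delta$ plus a smooth
bounded potential, and
\begin{equation}\label{sum}
 \spec\cH\subset\spec\cD_1^2+\spec\cD_2^2+\spec\cD_3^2 .
\end{equation}
Also $L_0(I-f^{-1}\nabla_W\nabla_W^*)=\cH-f$. Set
\[
 \gamma:=a^{89}.
\]
If $W=O(a^4)$ and
\begin{equation}\label{gap}
 \dist(f(\lambda),\spec\cH)\ge\gamma/2,
\end{equation}
then, by elliptic regularity, $L_0$ has a right inverse $L_0^{-1}$ with
\begin{equation}\label{L0inv}
 \|L_0^{-1}\|_{H^m\to H^m}\le C_m\gamma^{-1},\qquad m\ge0 .
\end{equation}

On the axis $j$ we use the block $B$ with its own parameter $\rho_j$.

\begin{proposition}\label{choice}
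For small $a$ there are rational numbers $\rho_1,\rho_2,\rho_3\in[1,2]$ and
closed sets $J_{j,A},J_{j,B}$ with $J_{j,A}\cup J_{j,B}=[1,R]$, $j=1,2,3$,
with the following property. Let $X\in\{A,B\}$, let $W_j$ be the periodic
repetition of the block $X$, and let the two other components of $W$ be
arbitrary periodic concatenations. Then \eqref{gap} holds for all
$\lambda\in J_{j,X}$.
\end{proposition}

\begin{proof}
The operator $\cD_w(\lambda)$ is a perturbation of size $Ca^4$ of the free
Dirac operator on a circle of length at most $3\Lambda$. Its ordered
eigenvalues are functions of $\lambda$ with Lipschitz constant $Ca^4$, and at
most $C\Lambda$ of them meet $[-2R-1,2R+1]$. Let $\cE_k$ be the set of squares
of these functions for all eight words on the axis $k$. Let $\cE$ be the
corresponding set for the single word $AAA$. It does not depend on the
$\rho_k$, and the word $BBB$ on the axis $j$ is accounted for by $\rho_j^2\cE$.

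For $\{j,k,l\}=\{1,2,3\}$, let $J_{j,A}$ be the set of $\lambda$ such that
\[
 |f(\lambda)-e(\lambda)-e'(\lambda)-e''(\lambda)|\ge\gamma
 \quad\text{for all }(e,e',e'')\in\cE\times\cE_k\times\cE_l .
\]
Define $J_{j,B}$ in the same way with $\rho_j^2e$ in place of $e$. By
\eqref{sum} and Lemma \ref{thin}, these sets have the stated property. It
remains to make them cover $[1,R]$.

Choose the $\rho_j$ in $[1,2]\cap\gamma\Z$, and fix $\rho_k,\rho_l$. Each
function $f-e-e'-e''$ increases with slope at least $1/3$. So the complement
of $J_{j,A}$ is a union of at most $C\Lambda^3$ intervals of length at most
$6\gamma$, which do not depend on $\rho_j$. Pick a point $\lambda_*$ in each.
If some $\lambda$ lies outside $J_{j,A}\cup J_{j,B}$, then
\[
 |f(\lambda_*)-\rho_j^2e(\lambda_*)-e'(\lambda_*)-e''(\lambda_*)|\le C\gamma
\]
for one of these points and one of the $C\Lambda^3$ triples. By Lemma
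\ref{thin}, $e\ge c\Lambda^{-2}$. Each such inequality thus holds for at most
$C\Lambda^2$ values of $\rho_j$. In all, at most $C\Lambda^8\le Ca^{-88}$
values out of more than $a^{-89}$ are excluded. The three indices $j$ together
exclude a proportion at most $Ca<1$ of the triples $(\rho_1,\rho_2,\rho_3)$.
\end{proof}

\section{Realization of the model by a dielectric}

For a permittivity $\eps$ we set $L_\eps:=\curl\curl-\lambda\eps$. This
section is devoted to the following statement.

\begin{proposition}\label{realize}
There is a function $f$ satisfying \eqref{fcond} such that, for small $a$,
the following holds. To each $W=(W_j(x_j))_{j}=O(a^4)$ one can associate a
smooth real symmetric matrix field $\eps_W$, independent of $\lambda$, with
$\|\eps_W-I\|_\infty\le Ca$ and these properties.
\begin{enumerate}
\item $\eps_W(x)$ is a polynomial in finitely many derivatives of $W$ at $x$.
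Its coefficients are $\Z^3$-periodic functions of $x$ which do not depend on
$W$.
\item Whenever \eqref{gap} holds, $\|L_{\eps_W}E\|_{L^2}\ge c\gamma\|E\|_{L^2}$
for all $E\in L^2$ with $\curl\curl E\in L^2$.
\end{enumerate}
\end{proposition}

\subsection{Symbols and elementary gratings}

Set $P=90$, $D=-i\nabla$ and $\nu=a^2\lambda$. The variable $y\in\R^3$ is the
symbol of $aD$, and the monomial $\nu^ky^\alpha$ has \emph{degree}
$2k+|\alpha|$. We consider matrix differential operators
\[
 \sum b_{\alpha k}(x)\,\nu^k(aD)^\alpha
\]
of degree bounded independently of $a$, with coefficients independent of
$\lambda$. Such an operator is in $\cO^r$ if all $b_{\alpha k}=O(a^r)$. It is
in $\cZ$ if $b_{\alpha k}=O(a^{P+1-2k-|\alpha|})$. The Leibniz rule gives the
following.
\begin{itemize}
\item $\cO^r\cO^{r'}\subset\cO^{r+r'}$, and symbols multiply modulo
$\cO^{r+r'+1}$. Modulo $\cO^{r+1}$, the symbol of the adjoint of an element
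of $\cO^r$ is the adjoint matrix.
\item $\cZ$ is stable under adjoints and under multiplication by $\cO^0$. It
contains $\cO^{P+1}$, and all terms of degree greater than $P$ of elements of
$\cO^0$.
\item An element of $\cZ$ of order $m$ maps $H^{n+m}$ to $H^n$ with norm at
most $C_na^{P+1}$.
\end{itemize}
Let $\cS$ be the real vector space of matrix polynomials $\sigma(y,\nu)$ of
degree at most $P$ such that $\sigma^*=\sigma$ and
$\overline{\sigma(y,\nu)}=\sigma(-y,\nu)$ for real $y,\nu$. These are the
symbols of real, symmetric operators with constant coefficients. Let
$\cS_0\subset\cS$ consist of those which do not depend on $\nu$.

Put $M=\curl\curl-\lambda$. On fields $e^{i\eta\cdot x/a}u(x)$ it acts on $u$
by an operator $M_\eta$ with symbol
$a^{-2}(|\zeta|^2I-\zeta\zeta^T-\nu I)$, where $\zeta=\eta+y$. The symbol of
$\lambda M_\eta^{-1}$ is that of the dyadic Green's function,
\begin{equation}\label{green}
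 \frac{\nu I-(\eta+y)(\eta+y)^T}{|\eta+y|^2-\nu}.
\end{equation}
For $\eta\ne0$, let $G_\eta(y,\nu)$ be its Taylor polynomial of degree $P+2$
at the origin. We use the same letter for the operator. Then
\begin{equation}\label{Gprop}
 G_\eta\in\cO^0,\qquad G_\eta^*=G_\eta,\qquad
 G_{-\eta}(y,\nu)=G_\eta(-y,\nu),\qquad M_\eta G_\eta-\lambda I\in\cZ .
\end{equation}
For a complex symmetric matrix $\mathsf A$, the second order effect of the
grating $\mathsf Ae^{i\eta\cdot x/a}+\bar{\mathsf A}e^{-i\eta\cdot x/a}$ is
described by
\[
 F_{\eta,\mathsf A}:=\text{the terms of degree}\le P\text{ in }\
 \bar{\mathsf A}G_\eta\mathsf A+\mathsf AG_{-\eta}\bar{\mathsf A}.
\]
It belongs to $\cS$. We write
$F^\flat_{\eta,\mathsf A}(y):=F_{\eta,\mathsf A}(y,|y|^2)\in\cS_0$ for its
value on the light cone.

\begin{lemma}\label{gratings}
There are finitely many $\eta_j\in2\pi\Z^3\setminus\{0\}$, with
$\eta_j\ne\pm\eta_k$ for $j\ne k$, and complex symmetric $\mathsf A_j$, such
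that $F_j:=F_{\eta_j,\mathsf A_j}$ have the following properties.
\begin{enumerate}
\item The $F_j^\flat$ and the constant real symmetric matrices span $\cS_0$.
\item There are a real symmetric matrix $U^0$ and real polynomials $p_0,p_1$
with
\[
 U^0+\sum_jF_j^\flat(y)=p_0(|y|^2)I+p_1(|y|^2)yy^T .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{span} in the Appendix, the constants and all the
$F^\flat_{\eta,\mathsf A}$ span $\cS_0$. Let $\mathcal N\subset\cS_0$ be
spanned by the constants, the $|y|^{2k}I$ and the $|y|^{2k}yy^T$. For
$\mathsf O\in O(3)$,
\[
 F^\flat_{\mathsf O\eta,\mathsf O\mathsf A\mathsf O^T}(y)
 =\mathsf O\,F^\flat_{\eta,\mathsf A}(\mathsf O^Ty)\,\mathsf O^T .
\]
The average over $\mathsf O$ is an equivariant matrix polynomial, so it lies
in $\mathcal N$. Consequently, a linear form on $\cS_0/\mathcal N$ which is
nonnegative on all the $F^\flat_{\eta,\mathsf A}$ vanishes on all of them, and
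is zero. So $0$ is interior to the convex hull, in $\cS_0/\mathcal N$, of
finitely many of these elements. Add finitely many more to obtain property 1.

Both conditions are open. We may thus take the $\eta_j$ in $2\pi\mathbb Q^3$,
with $\eta_j\ne\pm\eta_k$. Since
$F^\flat_{n\eta,\mathsf A}(y)=F^\flat_{\eta,\mathsf A}(y/n)$, we may then take
them in $2\pi\Z^3$. An interior point of a polytope is a combination of all
the generating points with positive weights. Absorbing the square roots of
these weights into the $\mathsf A_j$ gives property 2.
\end{proof}

These gratings do not depend on $a$. We now fix
\begin{equation}\label{fdef}
 f(\lambda):=\lambda\bigl(1+a^2p_0(\nu)\bigr),
\end{equation}
which satisfies \eqref{fcond}.

\subsection{The effective operator}

We look for $\eps_W=I+V$ in the form
\begin{equation}\label{ansatz}
 V=a^2U(x)+a\sum_j(1+t_j(x))\bigl(\mathsf A_je^{i\eta_j\cdot x/a}
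 +\bar{\mathsf A}_je^{-i\eta_j\cdot x/a}\bigr)
 =:\sum_\eta V_\eta(x)e^{i\eta\cdot x/a},
\end{equation}
with $U=O(1)$ real symmetric and $t_j=O(1)$ real. For $\eta\in2\pi\Z^3$, let
$C^0_\eta=\delta_{\eta,0}I$, and define recursively
\[
 K^{n+1}_\eta=\sum_{\eta'}V_{\eta-\eta'}C^n_{\eta'},\qquad
 C^{n+1}_\eta=G_\eta K^{n+1}_\eta\ \ (\eta\ne0),\qquad C_0^{n+1}=0 .
\]
The sums are finite and $K^n_\eta,C^n_\eta\in\cO^n$. Set
\[
 \mathcal Cu:=\sum_{n=0}^P\sum_\eta e^{i\eta\cdot x/a}C^n_\eta u,\qquad
 \Leff:=M-\lambda\sum_{n=1}^{P+1}K^n_0 .
\]
In $L_{\eps_W}\mathcal Cu=(M-\lambda V)\mathcal Cu$, the term with $\eta=0$ is
$\Leff u$. The coefficient of $e^{i\eta\cdot x/a}$, $\eta\neq0$, is
\[
 \sum_{n=1}^P(M_\eta G_\eta-\lambda)K^n_\eta u-\lambda K^{P+1}_\eta u .
\]
By \eqref{Gprop}, for some $m$ independent of $a$,
\begin{equation}\label{corrector}
 \|L_{\eps_W}\mathcal Cu-\Leff u\|_{L^2}\le Ca^{P+1}\|u\|_{H^m},\qquad
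 \|\mathcal Cu\|_{L^2}\le C\|u\|_{H^m}.
\end{equation}
The operator $K_0^n$ is the sum of the products
\[
 V_{-\theta_{n-1}}G_{\theta_{n-1}}V_{\theta_{n-1}-\theta_{n-2}}\cdots
 G_{\theta_1}V_{\theta_1}
\]
over nonzero $\theta_1,\dots,\theta_{n-1}$. Reversing the order of the
$\theta_i$ shows that it is symmetric. Changing their signs shows that it is
real. Moreover $K^1_0=a^2U$, and $K_0^2$ has the symbol
$a^2\sum_j(1+t_j)^2F_j$ modulo $\cO^3+\cZ$.

\begin{lemma}\label{match}
Let $W=O(a^4)$. There are $U=O(1)$, $t_j=O(a)$ and $T\in I+\cO^2$ such that
\begin{equation}\label{congr}
 T^*L_0T-\Leff\in\lambda\cZ .
\end{equation}
The functions $U,t_j$ are polynomials in the derivatives of $W$ at the same
point, with constant coefficients independent of $W$ and $\lambda$.
\end{lemma}

\begin{proof}
Let $S$ be an operator whose symbol $S(x,\cdot)=O(1)$ takes values in the
elements of $\cS$ of degree at most $P-2$. Take $T=I+\mathcal B$, where
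\[
 \mathcal B=a^2\bigl[(\nu I-yy^T)\circ S+\tfrac12p_1(|y|^2)yy^T\bigr],
 \qquad y=aD .
\]
Since $\curl\nabla=0$, we have the exact identity
\[
 M\mathcal B=\lambda a^2\bigl[(|y|^2-\nu)\circ S
 -\tfrac12p_1(|y|^2)yy^T\bigr]\in\lambda\cO^2 .
\]
Next, $\curl_W=\curl+\lambda W\times$. Hence $\curl_W^*\curl_W-\curl\curl$ is
$\lambda$ times a sum of terms of the types $a^{-1}W(aD)$, $\partial W$ and
$a^{-2}\nu W^2$. These all lie in $\cO^3$. Therefore
\[
 L_0-M\in-\lambda a^2p_0(\nu)I+\lambda\cO^3 .
\]
Write $\bp=(U,(t_j),S)$. It follows that
$\Psi(\bp):=\lambda^{-1}(T^*L_0T-\Leff)$ is a real symmetric operator in
$\cO^2$. Its coefficients are polynomials in the derivatives of $\bp$ and $W$.
Modulo $\cO^3+\cZ$, its symbol is $a^2\sigma(\bp(x))$, where
\[
 \sigma(\bp)=U+\sum_j(1+t_j)^2F_j+2(|y|^2-\nu)S-p_1(|y|^2)yy^T-p_0(\nu)I .
\]

An element of $\cS$ which vanishes for $\nu=|y|^2$ equals $2(|y|^2-\nu)S$ for
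some admissible constant $S$. By part 2 of Lemma \ref{gratings}, there is thus
a constant $\bp^0=(U^0,0,S^0)$ with $\sigma(\bp^0)=0$. By part 1, the
differential $\sigma'(\bp^0)$ maps onto $\cS$. Fix a linear right inverse
$\mathcal R$ of it. It does not depend on $a$.

Suppose that $\bp=\bp^0+O(a)$ and $\mathbf h=O(a^{r-2})$ with $r\ge3$. Then
\begin{equation}\label{lin}
 \Psi(\bp+\mathbf h)-\Psi(\bp)=a^2\sigma'(\bp^0)\mathbf h
 \quad\text{modulo }\cO^{r+1}+\cZ .
\end{equation}
Indeed, the $V_\eta$ with $\eta\ne0$ change by $O(a^{r-1})$, while $V_0$
changes by $O(a^r)$ and $\mathcal B$ by an element of $\cO^r$. So the changes
of $K_0^n$ for $n\ge3$, of $\lambda^{-1}\mathcal B^*M\mathcal B$, and of
$\lambda^{-1}T^*(L_0-M)T$ lie in $\cO^{r+1}$. In the remaining terms, each
commutator and each further factor $t_j$ or $\mathbf h$ gains a factor $a$.

We start from $\Psi(\bp^0)\in\cO^3+\cZ$ and argue by induction. Assume that
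$\bp=\bp^0+O(a)$ and $\Psi(\bp)\in\cO^r+\cZ$, with $3\le r\le P$. This means
that a coefficient of degree $n$ is $O(a^{\min(r,P+1-n)})$. The terms of
degree greater than $P-r$ are then in $\cZ$. Let $b=O(a^r)$ be the part of the
symbol of degree at most $P-r$. As $\Psi(\bp)$ is real and symmetric, the
Leibniz rule gives $b-b^*=O(a^{r+1})$, and $(b+b^*)/2$ takes values in $\cS$.
With $\mathbf h=-a^{-2}\mathcal R(b+b^*)/2$, formula \eqref{lin} yields
$\Psi(\bp+\mathbf h)\in\cO^{r+1}+\cZ$. After the step $r=P$ we have
\eqref{congr}. Every step is a pointwise polynomial operation on derivatives,
which gives the last assertion.
\end{proof}

\subsection{Transfer of the resolvent bound}

\begin{proof}[Proof of Proposition \ref{realize}]
Define $\eps_W$ by \eqref{ansatz} and Lemma \ref{match}. The exponentials in
\eqref{ansatz} are $\Z^3$-periodic, so part 1 holds. Assume \eqref{gap}.

Let $\Pi$ be the Fourier projection onto $|\xi|^2\le2R$, and let $h=\Pi E$.
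Put $T'=\sum_{n=0}^P(-\mathcal B)^n$, so that $TT'=T'T\in I+\cZ$, and
\[
 u=T'L_0^{-1}T'^*h,\qquad F=\mathcal Cu .
\]
By \eqref{L0inv}, $\|u\|_{H^m}\le C_m\gamma^{-1}\|h\|$ for every $m$. Here and
below, norms without a subscript are $L^2$ norms. From \eqref{congr} and
\eqref{corrector} we obtain
\[
 \|F\|\le C\gamma^{-1}\|h\|,\qquad
 \|L_{\eps_W}F-h\|\le Ca^{P+1}\gamma^{-1}\|h\|=Ca^2\|h\| .
\]
Since $F$ lies in every Sobolev space,
\[
 \|h\|^2=\langle E,h\rangle
 =\langle L_{\eps_W}E,F\rangle-\langle E,L_{\eps_W}F-h\rangle .
\]
Hence $\|\Pi E\|\le C\gamma^{-1}\|L_{\eps_W}E\|+Ca^2\|E\|$.

The symbol of $M$ has the eigenvalues $-\lambda$ and $|\xi|^2-\lambda$. Both
have modulus at least $1$ for $|\xi|^2>2R$. Therefore
\[
 \|(I-\Pi)E\|\le\|ME\|\le\|L_{\eps_W}E\|+Ca\|E\| .
\]
Adding the two estimates proves part 2 for small $a$.
\end{proof}

\section{The random medium}

All permittivities in this section lie between $1/2$ and $2$. A
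\emph{solution} in a cube $Q$ is a field $H\in L^2(Q)$ with
$\curl H\in L^2_{loc}(Q)$ which satisfies $\curl\eps^{-1}\curl H=\lambda H$
weakly. Testing with $\psi^2H$ gives the Caccioppoli inequality
\begin{equation}\label{cacc}
 \|\psi\curl H\|\le C\bigl(\|\psi H\|+\||\nabla\psi|H\|\bigr)
\end{equation}
for compactly supported Lipschitz $\psi$. Distances are taken in the maximum
norm, and $\|H\|_Q$ is the norm in $L^2(Q)$. The operators $\cM_\eps$ and
$\eps^{-1}\curl\curl$, the latter in $L^2(\eps\,dx)$, have the forms
$\mathcal T^*\mathcal T$ and $\mathcal T\mathcal T^*$. So they have the same
nonzero spectrum.

\subsection{The walls}

\begin{lemma}\label{cut}
Let $\cM$ be a Maxwell operator on $\R^3$, or on a cube with periodic boundary
conditions, and let $\lambda\in[1,R]\setminus\spec\cM$. Let $H$ be a solution,
for the same permittivity, in a cube $Q$. Let $\chi$ be a Lipschitz function
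such that the $1$-neighborhood of its support lies in $Q$, and let $\Sigma$ be
the $1$-neighborhood of the support of $\nabla\chi$. Then
\[
 \|\chi H\|\le C\bigl(1+\|(\cM-\lambda)^{-1}\|\bigr)\|\nabla\chi\|_\infty
 \|H\|_\Sigma .
\]
\end{lemma}

\begin{proof}
Let $\varphi=(\cM-\lambda)^{-1}(\chi H)$. The equations for $\varphi$ and $H$
give
\[
 \|\chi H\|^2=\langle\eps^{-1}(\nabla\chi\times H),\curl\varphi\rangle
 -\langle\eps^{-1}\curl H,\nabla\chi\times\varphi\rangle .
\]
Now use \eqref{cacc} and
$\|\varphi\|+\|\curl\varphi\|\le C(1+\|(\cM-\lambda)^{-1}\|)\|\chi H\|$.
\end{proof}

Apply (H2) to the values $1$ and $1+\delta/24$, and divide by $\eps_*$. We get
$\alpha<1<\beta$, both within $\delta/24$ of $1$, such that fields with values
in a neighborhood of $I$ are $H$-limits of $\{\alpha,\beta\}$-valued scalar
fields. Fix $a$ so small that Propositions \ref{choice} and \ref{realize}
apply and that every $\eps_W$ takes its values in this neighborhood.

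Call $q\in4\N$ \emph{admissible} if $q/2$ is a multiple of $\Lambda$ and of
the three numbers $\Lambda/\rho_j$. There are arbitrarily large admissible
$q$. Let $W_j$ be $q$-periodic, made of blocks $A$ on $[0,q/2]$ and of blocks
$B$ on $[q/2,q]$. Then $\eps_W$ is $q\Z^3$-periodic. The middle planes of the
walls are
\[
 \mathcal P_{j,A}=\{x_j\in q/4+q\Z\},\qquad
 \mathcal P_{j,B}=\{x_j\in3q/4+q\Z\}.
\]

\begin{proposition}\label{walls}
There are $\tau\in(0,\delta/3]$ and $c_1>0$ such that, for every large
admissible $q$, there is a $q\Z^3$-periodic $\eps_0$ with values in
$\{\alpha,\beta\}$ and with the following property. Let $\lambda\in J_{j,X}$,
and let $x\in\Z^3$ be within distance $3$ of $\mathcal P_{j,X}$. Suppose that
$0\le s_i\le\tau$ on all cells meeting $Q_{q/4}(x)$. Then every solution in
this cube, for the medium \eqref{medium}, satisfies
\begin{equation}\label{barrier}
 \|H\|_{Q_1(x)}\le2e^{-c_1q}\|H\|_{Q_{q/4}(x)} .
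\end{equation}
\end{proposition}

\begin{proof}
Write $s(\cdot)$ for the step function with values $s_i$ on these cells and
$0$ elsewhere. We first treat the anisotropic medium $\eps_We^s$. Let $W'$ be
obtained from $W$ by replacing $W_j$ with the periodic repetition of $X$. By
part 1 of Proposition \ref{realize}, $\eps_{W'}=\eps_W$ on $Q_{q/4}(x)$. By
Proposition \ref{choice} and part 2 of Proposition \ref{realize},
\[
 \|L_{\eps_{W'}e^s}E\|\ge(c\gamma-C\tau)\|E\| .
\]
Fix $\tau$ so small that $C\tau\le c\gamma/2$. Then
$\|(\cM_{\eps_{W'}e^s}-\lambda)^{-1}\|\le C/\gamma$, and neither this bound
nor $\tau$ depends on $q$. Apply Lemma \ref{cut} with
$\|\nabla\chi\|_\infty\le C/r_0$, where $r_0$ is a large multiple of
$1/\gamma$. We get
\[
 \|H\|_{Q_r(x)}\le\tfrac12\|H\|_{Q_{r+2r_0+2}(x)}
\]
as long as $r+2r_0+2<q/4$. By iteration, \eqref{barrier} holds for $\eps_We^s$
without the factor $2$, with $c_1$ independent of $q$.

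Now fix $q$. By (H2), applied in one period, there are $q\Z^3$-periodic
$\{\alpha,\beta\}$-valued fields $\eps_n$ which $H$-converge to $\eps_W$. We
claim that $\eps_0=\eps_n$ works for large $n$. Suppose not. By periodicity,
after passing to a subsequence, there are fixed $j,X,x$, parameters
$\lambda_n\to\lambda\in J_{j,X}$ and $s^n\to s$, and solutions $H_n$ for
$\eps_ne^{s^n}$ with
\[
 \|H_n\|_{Q_{q/4}(x)}=1,\qquad\|H_n\|_{Q_1(x)}>2e^{-c_1q}.
\]
By locality, $\eps_ne^{s^n}$ $H$-converges to $\eps_We^s$. We have
$\dive H_n=0$, so \eqref{cacc} shows that $H_n$ is bounded in $H^1_{loc}$. We
may assume that $H_n\to H$ in $L^2_{loc}$ and that
$E_n:=(\eps_ne^{s^n})^{-1}\curl H_n\rightharpoonup E$. Here
$\curl E_n=\lambda_nH_n$ and $\dive(\eps_ne^{s^n}E_n)=0$. By (H1),
$\curl H=\eps_We^sE$ and $\curl E=\lambda H$. Thus $H$ is a solution for
$\eps_We^s$, with $\|H\|_{Q_{q/4}(x)}\le1$ and
$\|H\|_{Q_1(x)}\ge2e^{-c_1q}$. This contradicts the first part.
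\end{proof}

\subsection{Estimates at all scales}

We give the $s_i$ the density
\begin{equation}\label{density}
 (1-\kappa)\,\tau^{-1}\one_{[0,\tau]}+\kappa\,(3/\delta)\one_{[0,\delta/3]},
\end{equation}
where $\kappa\in(0,1)$ will be chosen last. It is bounded by $1/\tau$.

\begin{lemma}\label{wegner}
Let $\cM_Q$ be the operator with periodic boundary conditions on a cube $Q$ of
side $L\ge2$. For $\lambda\in[1,R]$,
\[
 \Prob\bigl(\|(\cM_Q-\lambda)^{-1}\|>L^7\bigr)\le C/(\tau L),
\]
where $C$ does not depend on $q$, $\eps_0$ or $\kappa$.
\end{lemma}

\begin{proof}
The kernel of $\cM_Q$ does not depend on $\eps$. Let $\lambda_n(s)$ be the
positive eigenvalues in increasing order. By comparison with the vacuum, only
$CL^3$ of them can be smaller than $2R$. The function $-\log\lambda_n$ is
nondecreasing in each of the at most $(L+1)^3$ variables $s_i$. It increases
by $t$ when all of them increase by $t$. By Stollmann's lemma
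\cite{Stollmann}, such a function lies in a given interval of length $h$ with
probability at most $(L+1)^3h/\tau$. Take $h=CL^{-7}$ and sum over $n$.
\end{proof}

Call $Q_L(x)$ \emph{good} if every solution in it satisfies
\[
 \|H\|_{Q_{L/3}(x)}\le L^{-15}\|H\|_{Q_L(x)},
\]
and \emph{bad} otherwise. This depends only on the $s_i$ of the cells meeting
the cube. By the compactness used above, the bad parameters form a countable
union of closed sets. Let $p(L)$ be the supremum, over $x\in\R^3$ and
$\lambda\in[1,R]$, of the probability that $Q_L(x)$ is bad.

\begin{proposition}\label{scales}
If $q$ is large and then $\kappa$ is small, $p(L_k)\to0$ for
$L_k=6q\cdot30^k$.
\end{proposition}

\begin{proof}
\emph{The first scale.} Fix $x$ and $\lambda$. For each $j$ choose $X$ with
$\lambda\in J_{j,X}$. Then choose two planes of $\mathcal P_{j,X}$, one on
each side of $x$, at distance between $q$ and $2q$ from it. The six planes
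bound a box containing $Q_{L_0/3}(x)$. Let $\chi=1$ on the box and $\chi=0$
outside its $1$-neighborhood. The set $\Sigma$ of Lemma \ref{cut} is covered
by $Cq^2$ unit cubes as in Proposition \ref{walls}, and the concentric cubes
of side $q/4$ lie in $Q_{L_0}(x)$.

Suppose that $s_i\le\tau$ on all cells meeting $Q_{L_0}(x)$ and that the
periodic resolvent on this cube has norm at most $L_0^7$. Lemma \ref{cut} and
\eqref{barrier} give
\[
 \|H\|_{Q_{L_0/3}(x)}\le CL_0^7\,q\,e^{-c_1q}\|H\|_{Q_{L_0}(x)} .
\]
So the cube is good if $q$ is large. By Lemma \ref{wegner},
\begin{equation}\label{p0}
 p(L_0)\le C/(\tau L_0)+\kappa(L_0+1)^3 .
\end{equation}

\emph{The induction step.} Let $L=L_k$. Consider the cubes $Q_L(z)$ with
$z\in x+(L/3)\Z^3$. For $t\in\{6L,12L\}$, let $\mathcal F_t$ be the family of
those with $t-L\le|z-x|_\infty\le t+L$. Each family has at most $90^3$
members, all contained in $Q_{30L}(x)$. The two families depend on disjoint
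sets of cells. Hence, outside an event of probability $90^6p(L)^2$, one family
$\mathcal F_t$ consists of good cubes.

Let $H$ be a solution in $Q_{30L}(x)$. Up to a null set, each $Q_L(z)$ is the
union of $27$ cubes $Q_{L/3}(z')$. Using goodness twice, we get
\[
 \|H\|_{Q_{L/3}(z)}\le CL^{-30}\|H\|_{Q_{30L}(x)}
 \quad\text{if }\ \bigl||z-x|_\infty-t\bigr|\le L/2 .
\]
Apply Lemma \ref{cut} with $\chi=1$ on $Q_{2t}(x)$ and $\chi=0$ outside
$Q_{2t+2}(x)$. If the periodic resolvent on $Q_{30L}(x)$ has norm at most
$(30L)^7$, then
\[
 \|H\|_{Q_{10L}(x)}\le CL^{-23}\|H\|_{Q_{30L}(x)}
 \le(30L)^{-15}\|H\|_{Q_{30L}(x)},
\]
provided that $q$ is large. We have proved
\begin{equation}\label{rec}
 p(L_{k+1})\le90^6p(L_k)^2+C/(\tau L_k).
\end{equation}
Recall that $\tau$ does not depend on $q$. Choose $q$, then $\eps_0$, then
$\kappa$, so that \eqref{p0} gives $p(L_0)\le\frac14\,90^{-6}$ and the last
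term of \eqref{rec} is at most $\frac18\,90^{-6}$. Then
$p(L_k)\le\frac14\,90^{-6}$ for all $k$. So
$p(L_{k+1})\le\frac14p(L_k)+C/(\tau L_k)$, and $p(L_k)\to0$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $q$, $\eps_0$ and the density \eqref{density} as in Proposition
\ref{scales}. Part 1 follows from $|\eps_0-1|\le\delta/24$ and
$0\le s_i\le\delta/3$.

For part 2, let $\lambda>0$ and $\lambda'=\lambda e^{\delta/6}$. A Weyl
sequence for the vacuum at $\lambda'$, used for the operator
$\eps_0^{-1}\curl\curl$, gives
$\dist(\lambda',\spec\cM_{\eps_0})\le\lambda'\delta/12$. So
$\lambda e^{s_*}\in\spec\cM_{\eps_0}$ for some $s_*\in[0,\delta/3]$. This
means that $\lambda$ is in the spectrum for the medium $\eps_0e^{s_*}$. Choose
a Weyl sequence of compactly supported electric fields for that medium. The
density is positive, so almost surely there are arbitrarily large cubes on
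which all $s_i$ are arbitrarily close to $s_*$. Translating the fields into
these cubes by vectors of $q\Z^3$ shows that $\lambda\in\spec\cM_\eps$ almost
surely. It is enough to apply this to rational $\lambda$.

For parts 3 and 4, let $\lambda\in[1,R]$ and $L=L_{k+1}$. View $Q_L$ as a
torus. Cover $Q_L\setminus Q_{2L/3}$ by a bounded number of cubes
$Q_{L_k/3}(z)$ such that $Q_{L_k}(z)$ does not meet $Q_{L/3}$. Some of these
cubes wrap around the torus. Since $L$ is an even multiple of $q$, the medium
in each of them still has the same law as in the corresponding cube of $\R^3$.

With probability at least $1-Cp(L_k)-C/(\tau L)$, all these cubes are good and
$\|(\cM_L-\lambda)^{-1}\|\le L^7$. If $h$ is supported in $Q_{L/3}$, then
$H=(\cM_L-\lambda)^{-1}h$ is a solution in each of them. Hence, for large $k$,
\[
 \|H\|_{Q_L\setminus Q_{2L/3}}\le CL^{-15}\|H\|_{Q_L}\le CL^{-8}\|h\|
 \le L^{-7}\|h\| .
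\]
This is \eqref{start}. Theorem \ref{msa} applies at every $\lambda\in[1,R]$,
and finitely many of the resulting intervals cover $[1,R]$.
\end{proof}

\appendix
\section{Appendix}
\subsection{Spanning lemma}

\begin{lemma}\label{span}
The constant real symmetric matrices and the polynomials
$F^\flat_{\eta,\mathsf A}$, with $\eta\in\R^3\setminus\{0\}$ and $\mathsf A$
complex symmetric, span $\cS_0$.
\end{lemma}

\begin{proof}
Let $|\eta|=1$ and $u=\eta\cdot y$. For $\nu=|y|^2$, the denominator of
\eqref{green} is $1+2u$. The homogeneous parts of degree $n\ge1$ of
\eqref{green} are therefore $X_1=2u\,\eta\eta^T-\eta y^T-y\eta^T$ and
\[
 X_n=(-2u)^{n-2}\bigl[|y|^2I-yy^T+2u(\eta y^T+y\eta^T)
 -4u^2\eta\eta^T\bigr],\qquad n\ge2 .
\]
Scaling $\eta$ separates the degrees. So the span contains
$\bar{\mathsf A}X_n\mathsf A+(-1)^n\mathsf AX_n\bar{\mathsf A}$ for
$1\le n\le P$. For real vectors $v,w$, take $\mathsf A=vv^T+ww^T$ if $n$ is
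even and $\mathsf A=vv^T+iww^T$ if $n$ is odd. Subtract the contributions of
$vv^T$ and $ww^T$. We find that the span contains
\[
 (w\cdot X_nv)(vw^T+wv^T)\quad(n\text{ even}),\qquad
 i(w\cdot X_nv)(vw^T-wv^T)\quad(n\text{ odd}).
\]
In $\cS_0$, the even coefficients are real symmetric and the odd ones are
imaginary antisymmetric. Both spaces of matrices are spanned by the above ones
with $v\cdot w\ne0$. It thus suffices to prove, for $v\cdot w\neq0$, that the
polynomials $y\mapsto w\cdot X_nv$, $|\eta|=1$, span all homogeneous
polynomials of degree $n$.

Otherwise there is a nonzero sum $b$ of spherical harmonics of degrees
$n,n-2,\dots$ such that
\[
 \Phi(\eta):=\int_{|y|=1}b(y)\;w\cdot X_nv\;dS(y)=0\qquad\text{for all }|\eta|=1 .
\]
Let $b_l$ be the nonzero component of $b$ of highest degree, $l=n-2m$. Let $Y$
be the component of degree $l+2$ of $b_l(\eta)(\eta\cdot v)(\eta\cdot w)$ on
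the sphere. It is nonzero, because the prime polynomial $|\eta|^2$ divides
none of the three factors. By the Funk--Hecke formula, the kernel
$(\eta\cdot y)^n$ multiplies harmonics of degree $l$ by
\[
 c_{n,l}=\frac{4\pi\,n!}{(n-l)!!\,(n+l+1)!!}
\]
if $n-l$ is even and nonnegative, and by $c_{n,l}=0$ otherwise.

For $n=1$, the component of degree $3$ of $\Phi$ is $2c_{1,1}Y\ne0$. For
$n\ge2$, the component of degree $l+2$ of $(-2)^{2-n}\Phi$ is
\[
 \bigl(-c_{n-2,l+2}+4c_{n-1,l+1}-4c_{n,l}\bigr)Y
 =-4c_{n,l}\,\frac{(n-m)(n-m-1)}{n(n-1)}\,Y .
\]
Here we used $c_{n-1,l+1}=\frac{2m}{n}c_{n,l}$ and
$c_{n-2,l+2}=\frac{4m(m-1)}{n(n-1)}c_{n,l}$. Since $n-m=(n+l)/2$, this
vanishes only if $n=2$ and $l=0$. In that case $b$ is a constant and
$X_2=|y|^2I-zz^T$, where $z=y-2u\eta$ is a reflection of $y$. Then
$\Phi=\frac{8\pi}{3}\,b\,v\cdot w\ne0$. Every case gives a contradiction.
\end{proof}

\end{document}
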